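\documentclass[11pt, letterpaper]{article}
\usepackage{times}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\mass}{\mathbf{M}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\YMH}{YMH}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{Sharp Convergence of the Yang-Mills-Higgs Flow\\ on K\"ahler Manifolds}
\author{Claude}
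\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Yang-Mills-Higgs flow on a compact K\"ahler manifold of any dimension converges, without gauge transformations or subsequences, even when the curvature concentrates. The convergence is exponential if the double duals of the Harder-Narasimhan quotients are polystable. In every other case the $L^2$ distance to the limit is comparable to $t^{-1/2}$. The main tool is a \L ojasiewicz inequality with the optimal exponent $3/4$ which remains valid near singular limits. As an application, we show that the asymptotic formula of Haiden, Katzarkov, Kontsevich and Pandit does not extend to bundles whose graded object is singular.
\end{abstract}

\section{Introduction}

This paper is about the long-time behaviour of the Yang-Mills-Higgs flow. Over a compact Riemann surface, Wilkin \cite{Wilkin} proved that the flow converges, that the limit depends continuously on the initial data within each stratum, and that the limit is the graded object of the Harder-Narasimhan-Seshadri filtration. Here we prove convergence and continuity in all dimensions, and we find the order of convergence of every trajectory.

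We begin with the notation. Let $(X,\omega)$ be a compact connected K\"ahler manifold of complex dimension $n$ and volume one, and let $E$ be a Hermitian vector bundle of rank $r$ with unitary gauge group $\mathcal G$. A \emph{Higgs pair} $x=(A,\phi)$ consists of a smooth unitary connection and a smooth form $\phi\in\Omega^{1,0}(\End E)$ with $F_A^{0,2}=0$, $d_A''\phi=0$ and $\phi\wedge\phi=0$. Set
\[
K=i\Lambda(F_A+[\phi,\phi^*]),\qquad D''u=d_A''u+[\phi,u],\qquad \YMH(x)=\|K\|^2,
\]
where $\|\cdot\|$ is the $L^2$ norm. The \emph{Yang-Mills-Higgs flow} is
\begin{equation}\label{eqn:flow}
\frac{\partial A''}{\partial t}=d_A''K,\qquad \frac{\partial\phi}{\partial t}=[\phi,K].
\end{equation}
We identify $x$ with $(A'',\phi)$, so that this reads $\dot x=D''K$. A pair is \emph{critical} if $D''K=0$. Degrees are normalised so that $\deg E=\int_X\tr K$.

Let $0=E_0\subset E_1\subset\cdots\subset E_l=E$ be the Harder-Narasimhan filtration of $x(0)$ by saturated $\phi$-invariant subsheaves. Its quotients $Q_i=E_i/E_{i-1}$ have slopes $\nu_1>\cdots>\nu_l$. The \emph{type} $\mu\in\R^r$ lists each $\nu_i$ with multiplicity $\rank Q_i$, and $\B_\mu$ is the set of Higgs pairs of type $\mu$.

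\begin{thm}[Convergence of the flow]\label{thm:convergence}
Let $x(t)$ solve \eqref{eqn:flow} with $x(0)\in\B_\mu$. There are a closed set $Z$ of finite $(2n-4)$-dimensional Hausdorff measure, empty if $n=1$, and a critical Higgs pair $x_\infty$ on $X\setminus Z$ such that
\[
\|x(t)-x_\infty\|=O(t^{-1/2}),\qquad 0\le \YMH(x(t))-|\mu|^2=O(t^{-2}).
\]
Moreover $x(t)-x_\infty=O(t^{-1/2})$ in every $C^j$ norm on every compact subset of $X\setminus Z$. The map $x(0)\mapsto x_\infty$ is $\mathcal G$-equivariant, and it is continuous from $\B_\mu$ with the $C^\infty$ topology to $L^2$.
\end{thm}

The proof is in Section \ref{sec:convergence}. By a theorem of Li and Zhang \cite{LZ}, the limit is the double dual of the graded object of the Harder-Narasimhan-Seshadri filtration. The next theorem, proved in Sections \ref{sec:rates} and \ref{sec:algebraic}, shows that the rates above are sharp and says when they are attained. We write $f\asymp g$ if $f/g$ lies between two positive constants for large $t$.

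\begin{thm}[Order of convergence]\label{thm:rate}
If the Higgs sheaves $Q_1^{**},\dots,Q_l^{**}$ are all polystable, then each quantity estimated in Theorem \ref{thm:convergence} decays exponentially. Otherwise
\[
\|x(t)-x_\infty\|\asymp t^{-1/2},\qquad \YMH(x(t))-|\mu|^2\asymp t^{-2}.
\]
\end{thm}

It is known that the flow produces approximate Hermitian-Einstein structures on semistable Higgs bundles \cite{LZapprox}. We obtain the exact order of the error.

\begin{cor}[Approximate Hermitian-Einstein structures]\label{cor:semistable}
If $x(0)$ is semistable of slope $\nu$ and is not polystable, then $\sup_X|K(t)-\nu\id|\asymp t^{-1}$.
\end{cor}

These results rest on a gradient inequality which does not require $x$ to be near any smooth critical point. Let $\B(M)$ be the set of Higgs pairs with $\sup|K|\le M$ and $\sup|\phi|\le M$. Every trajectory stays in one of these sets.

\begin{thm}[\L ojasiewicz inequality]\label{thm:loja}
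There are a finite set $\mathcal V\subset\R$ and a constant $C$, depending only on $X$, $E$ and $M$, such that
\[
\dist(\YMH(x),\mathcal V)^{3/4}\le C\|D''K\|\qquad\text{for all }x\in\B(M).
\]
\end{thm}

A smaller exponent would force $\YMH(x(t))-|\mu|^2=o(t^{-2})$, so by Theorem \ref{thm:rate} the exponent $3/4$ is optimal.

For $n=1$ and $\phi=0$, convergence and the identification of the limit are due to R\aa de \cite{Rade} and Daskalopoulos \cite{Daskal}. R\aa de and Wilkin use Simon's method \cite{Simon}, which works near a smooth critical point and leaves the exponent undetermined. For $n\ge2$ the limit is usually singular. The known theorems then give convergence along sequences of times and modulo gauge transformations, and identify the limiting sheaf \cite{HT,DW,Jacob,Sibley,LZ,JZ}. For semistable bundles on projective manifolds with $\phi=0$, Sibley and Wentworth \cite{SW} proved that the limit varies continuously in a compactified moduli space.

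Finer information has been available when the limit is smooth and $\phi=0$. Haiden, Katzarkov, Kontsevich and Pandit \cite{HKKP} described the evolving Hermitian metric on a Riemann surface up to a bounded error. Their formula involves iterated logarithms, with coefficients determined by the lattice of subobjects of the same slope. Lam \cite{Lam} proved the formula in all dimensions for semistable bundles with locally free graded object. In those settings the rates above are what their formula leads one to expect. The optimal exponent at the trivial connection on a flat two-torus is studied in \cite{AH}.

An extension of the formula to higher dimensions, away from a set of codimension two, is anticipated in \cite{HKKP}. Lam expects it to hold for singular graded objects, using the lattice of subsheaves modulo codimension two. The following theorem, proved in Section \ref{sec:example}, shows that this is false. Let $h_t$ denote the evolving metric, written as an endomorphism relative to the initial metric.

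\begin{thm}[Dependence on the singularities]\label{thm:example}
For each integer $a\ge1$ there is a semistable bundle $E_a$ of rank two and degree zero on $\mathbb P^2$, with exactly one saturated subsheaf of rank one and degree zero, such that the following holds for every initial metric and $\phi=0$. On any set of positive measure, the mean of $\log\tr h_t$ is at least $\frac a2\log t-O(1)$. Also $\limsup t^2\YMH(x(t))\ge ca^2$, with $c>0$ independent of $a$.
\end{thm}

The lattice is the same for all $a$, and the formula would give $\log\tr h_t=\frac12\log t+O(1)$. We do not determine the correct leading coefficient in the singular case, and we do not prove that $t^2(\YMH(x(t))-|\mu|^2)$ has a limit.

The proof of Theorem \ref{thm:loja} uses no analyticity. If $D''K$ is small compared with a gap in the spectrum of $K$, then the eigenvectors above the gap nearly form a parallel sub-bundle. The integral of the sum of their eigenvalues is therefore close to the degree of an integral class. The main work is to show that the error is quadratic in $D''K$, even near bubbles. Diagonalising the moment map in this way is modelled on the finite-dimensional gradient inequalities of Neeman \cite{Neeman} and Woodward \cite{Woodward}. We also borrow two ideas from harmonic map theory: projection after a random shift \cite{HKL}, and joining singularities by a current of least mass \cite{BCL}.

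Section \ref{sec:prelim} collects formulas and known results. Section \ref{sec:convergence} proves Theorems \ref{thm:convergence} and \ref{thm:loja}. Section \ref{sec:rates} shows that only two orders of convergence occur, and Section \ref{sec:algebraic} tells them apart algebraically. Section \ref{sec:example} contains the examples.

\section{K\"ahler preliminaries}\label{sec:prelim}

Throughout, $m=2n$, inner products are real, and $c,C$ are positive constants which may change from line to line. The eigenvalues of $K$ are $\lambda_1\ge\cdots\ge\lambda_r$. A bar denotes the mean over $X$, and we set
\[
\sigma_k=\bar\lambda_1+\cdots+\bar\lambda_k,\qquad G=\|D''K\|.
\]

If $u$ is a Hermitian endomorphism, then $|d_Au|\le\sqrt2|D''u|$, and each eigenvalue $s_j$ of $u$ satisfies $|ds_j|\le|d_Au|$ almost everywhere. For smooth $f:\R\to\R$, the entries of $D''f(u)$ in an eigenbasis of $u$ are those of $D''u$ multiplied by divided differences of $f$.

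The map $K$ is a moment map. Explicitly, $K(x+b)=K(x)+dK_x(b)+O(|b|^2)$ pointwise, and for compactly supported Hermitian $u$,
\begin{equation}\label{eqn:moment}
\langle dK_x(b),u\rangle=-2\langle b,D''u\rangle .
\end{equation}
Along the flow this gives
\begin{equation}\label{eqn:heat}
\langle\dot K,u\rangle=-2\langle D''K,D''u\rangle,\qquad \frac d{dt}\YMH=-4G^2,\qquad\|\dot x\|=G .
\end{equation}
For each constant $\nu$, the function $|K-\nu\id|^2$ is a subsolution of the heat equation \cite[Lemma 6.1]{Simpson}. The orthogonal projection $\pi$ onto a saturated $\phi$-invariant subsheaf $S$ lies in $H^1$ and satisfies the Chern-Weil formula \cite[Lemma 3.2]{Simpson}
\begin{equation}\label{eqn:chernweil}
\int_X\tr(\pi K)=\deg S+\|D''\pi\|^2 .
\end{equation}

We use the following known results.

\begin{thm}[Simpson \cite{Simpson}, Li-Zhang \cite{LZ}]\label{thm:known}
\begin{enumerate}
\item The flow has a unique smooth solution for all $t\ge0$. It has the form $x(t)=g_t\cdot x(0)$, where $\dot g_t=-Kg_t$, $g_0=\id$, and $g$ acts on $d_A''$ and $\phi$ by conjugation.
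\item If $F_{A(t)}$ is bounded in $L^{2m}$ on an open set for all large $t$, then all covariant derivatives of $F_{A(t)}$ and $\phi(t)$ are bounded on its compact subsets for all large $t$.
\item Along some sequence $t_j\to\infty$, and modulo gauge transformations, $x(t_j)$ converges smoothly to a critical pair outside a closed set $\Sigma$ of Hausdorff codimension at least four. The eigenvalues of the limiting $K$ are the entries of $\mu$. The $\nu_i$-eigenbundle extends to the polystable reflexive Higgs sheaf $W_i=\Gr^{\mathrm S}(Q_i)^{**}$, where $\Gr^{\mathrm S}$ is the graded object of a Seshadri filtration.
\end{enumerate}
\end{thm}

Part (2) is the $\varepsilon$-regularity theorem \cite[Lemma 2.5, Theorem 2.6]{LZ}, followed by the usual higher derivative estimates (compare \cite{HT}). Part (3) is \cite[Theorem 1.1]{LZ}. The metric $h_t=g_t^*g_t$ solves a strictly parabolic equation whose coefficients depend smoothly on $x(0)$. Hence $x(T)$ depends continuously on $x(0)$ in $C^\infty$ for each finite $T$.

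The next lemma is also known (see \cite[Lemma 2.3]{LZ}). We give the proof because we need the dependence of the constant.

\begin{lem}\label{lem:bounded}
A trajectory starting in $\B(M_0)$ stays in $\B(M)$, where $M$ depends only on $X$, $r$ and $M_0$. On $\B(M)$ the quantities $\sup|\Lambda F_A|$, $\|F_A\|$ and $\|\nabla_A\phi\|$ are bounded.
\end{lem}

\begin{proof}
The maximum principle bounds $K$. In a unitary coframe put $N=\sum_\alpha[\phi_\alpha,\phi_\alpha^*]$. The Bochner formula for the holomorphic section $\phi$ gives
\[
\tfrac12\Delta|\phi|^2\ge|\nabla_A\phi|^2+|N|^2-C(1+|K|)|\phi|^2 .
\]
Commuting nilpotent matrices with $N=0$ must vanish. By homogeneity and compactness, $|\phi|^2\le C(|N|+\varrho^2)$, where $\varrho$ is the largest spectral radius of the $\phi_\alpha$. The flow preserves $\varrho$, so evaluating at a maximum of $|\phi|$ bounds $\phi$. Integrating the inequality bounds $\|\nabla_A\phi\|$. Finally, $\Lambda F_A$ is bounded and $\|F_A\|^2-\|\Lambda F_A\|^2$ is a topological constant.
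\end{proof}

\section{Convergence of the flow}\label{sec:convergence}

In this section we deduce Theorems \ref{thm:loja} and \ref{thm:convergence} from two propositions, which are proved afterwards. All constants in the propositions depend only on $X$, $E$ and $M$.

\begin{prop}[Regularity scale]\label{prop:scale}
There are $R_0\ge R_1>0$ such that each $x\in\B(M)$ has a $1$-Lipschitz function $\rho:X\to(0,R_0]$ with the following properties.
\begin{enumerate}
\item On $B_{\rho(p)}(p)$ we have $\|F_A\|_{L^{2m}}\le C\rho(p)^{-3/2}$, and there is a unitary frame in which $d^*A=0$ and $|A|\le C/\rho(p)$.
\item If $10\rho(p)\le s\le R_1$, then $\int_{B_{2s}(p)}|F_A|^2\ge cs^{m-4}$.
\item $\int_{B_R}\rho^{-7/2}\le CR^{m-7/2}$ for every ball of radius $R\le R_1$.
\item $\int_X\rho^{-2}\psi^2\le C\|\psi\|_{H^1}^2$ for every function $\psi\in H^1$.
\end{enumerate}
If $n=1$, then $\rho\ge c$.
\end{prop}

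\begin{prop}[Quantisation of eigenvalue sums]\label{prop:quant}
There is a finite set $\D\subset\R$ with the following property. Let $x\in\B(M)$, let $f:\R\to\R$ be nondecreasing and Lipschitz, and suppose that $\gamma=\int_X(f(\lambda_k)-f(\lambda_{k+1}))$ is positive. Then
\[
\dist(\sigma_k,\D)\le C\gamma^{-2}\|D''f(K)\|^2 .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:loja}]
Add $0$ and $\deg E$ to $\D$. Since $\YMH$ is bounded on $\B(M)$, it is enough to find a finite set $\mathcal V$ such that $\dist(\YMH(x),\mathcal V)\le C\epsilon^2$ whenever $0<\epsilon\le1$ and $G^2\le\epsilon^3$.

Put $\gamma_k=\bar\lambda_k-\bar\lambda_{k+1}$, and call $k$ a \emph{break} if $\gamma_k\ge\epsilon$. For each break, Proposition \ref{prop:quant} with $f(s)=s$ gives $d_k\in\D$ with
\begin{equation}\label{eqn:break}
|\sigma_k-d_k|\le C\epsilon^3/\gamma_k^2\le C\epsilon .
\end{equation}
Set $d_0=0$ and $d_r=\deg E$, and define the remaining $d_k$ by linear interpolation. The vector $\tau$ with $\tau_j=d_j-d_{j-1}$ belongs to a fixed finite set. Let $\mathcal V$ be the set of possible values of $|\tau|^2$.

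Between consecutive breaks the $\bar\lambda_j$ vary by at most $r\epsilon$. Hence $|\bar\lambda-\tau|\le C\epsilon$, and $|\sigma_k-d_k|\le C\epsilon$ for all $k$. Summation by parts gives
\[
|\bar\lambda|^2-|\tau|^2=2\sum_{k=1}^{r-1}\gamma_k(\sigma_k-d_k)-|\bar\lambda-\tau|^2 .
\]
Each term in the sum is $O(\epsilon^2)$. At a break this follows from \eqref{eqn:break}, and elsewhere from $\gamma_k<\epsilon$. Finally $\YMH(x)-|\bar\lambda|^2=\|\lambda-\bar\lambda\|^2\le CG^2$ by the Poincar\'e inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convergence}]
The trajectory lies in some $\B(M)$. By Theorem \ref{thm:known}(3) and bounded convergence,
\[
\F(t):=\YMH(x(t))-|\mu|^2
\]
decreases to zero. Since $\mathcal V$ is finite, there is $\eta>0$, depending only on $X,E,M,\mu$, such that $\F^{3/4}\le CG$ whenever $\F<\eta$. For such times \eqref{eqn:heat} gives $\dot\F\le-c\F^{3/2}$ and $\frac d{dt}\F^{1/4}\le-cG$. Therefore
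\begin{equation}\label{eqn:length}
\F(t)=O(t^{-2}),\qquad \ell(t):=\int_t^\infty G\,ds\le C\F(t)^{1/4}.
\end{equation}
So $x(t)$ has an $L^2$ limit $x_\infty$, and $\|x(t)-x_\infty\|\le\ell(t)=O(t^{-1/2})$.

Next we construct $Z$. The K\"ahler identities and Lemma \ref{lem:bounded} give $\|d_A^*F_A\|\le C\|d_A\Lambda F_A\|\le C(G+1)$. For a smooth function $\chi$ it follows that
\[
\Big|\frac d{dt}\int_X\chi|F_A|^2\Big|=2|\langle d_A^*(\chi F_A),\dot A\rangle|\le C_\chi(G+G^2).
\]
The right side is integrable in $t$. Hence the measures $|F_{A(t)}|^2dv$ converge weakly to a finite measure. Let $\rho_t$ be the regularity scale of $x(t)$, and let $Z$ be the zero set of the $1$-Lipschitz function $\liminf_{t\to\infty}\rho_t$. By Proposition \ref{prop:scale}(2), the limit measure gives mass at least $cs^{m-4}$ to every small closed ball of radius $2s$ centred on $Z$. Thus $\Hm^{m-4}(Z)<\infty$. If $n=1$, then $Z$ is empty.

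On a compact subset of $X\setminus Z$, the functions $\rho_t$ are bounded below for large $t$, so Theorem \ref{thm:known}(2) applies. The $\End E$-valued one-form $\dot x=D''K$ satisfies $D''\dot x=0$. It therefore solves the linear parabolic system
\[
\big(\partial_t+2(D''D''^*+D''^*D'')\big)\dot x=[\dot x,K].
\]
Interior estimates on the compact subset give
\begin{equation}\label{eqn:interior}
|\nabla_A^j\dot x(t)|\le C_j\Big(\int_{t-1}^tG^2\,ds\Big)^{1/2}.
\end{equation}
By Cauchy-Schwarz, the integral of the right side over $[T,2T]$ is at most $C_j(T\F(T-1))^{1/2}=O(T^{-1/2})$. Sum over dyadic intervals, and use induction on $j$ to replace $\nabla_A$ by a fixed connection. This proves the $C^j$ estimates. The limit is critical because $\dot x\to0$ locally.

Equivariance follows from uniqueness of solutions. For continuity, let $x'(0)\in\B_\mu$ be close to $x(0)$. Both trajectories lie in a common $\B(M)$, so \eqref{eqn:length} holds for both with the same constant as soon as $\F<\eta$. Given small $\epsilon>0$, choose $T$ with $\F(T)<\epsilon^4$. If $x'(0)$ is close enough to $x(0)$, then $\YMH(x'(T))-|\mu|^2<\epsilon^4$ and $\|x(T)-x'(T)\|<\epsilon$. Hence $\|x_\infty-x'_\infty\|\le C\epsilon$.
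\end{proof}

On $X\setminus(Z\cup\Sigma)$ the gauge transformations in Theorem \ref{thm:known}(3) have a convergent subsequence, since they relate two convergent sequences of connections. So the description of the limit given there applies to $x_\infty$.

\subsection{The regularity scale}

Here we prove Proposition \ref{prop:scale}. Write $F=F_A$ and fix a small $R_0$. We start with a version of the monotonicity formula of Price \cite{Price} and Tian \cite{Tian}.

\begin{lem}\label{lem:monotone}
For $x\in\B(M)$ and concentric balls of radii $s\le R\le R_0$,
\[
s^{4-m}\int_{B_s}|F|^2\le C\Big(R^{4-m}\int_{B_R}|F|^2+R^4\Big).
\]
In particular $\int_{B_s}|F|^2\le Cs^{m-4}$.
\end{lem}

\begin{proof}
If $n=1$, then $F$ is bounded and the claim is clear. Otherwise let $\Omega=\omega^{n-2}/(n-2)!$. As $F$ has type $(1,1)$, every skew-Hermitian two-form $b$ satisfies
\[
\tr(b\wedge F)\wedge\Omega=(\langle b,F\rangle-\langle\Lambda b,\Lambda F\rangle)\,dv .
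\]
Let $\tau$ be the distance from the centre and $\xi=\tau\partial_\tau$. Since $\Omega$ is parallel, $d\iota_\xi\Omega=(m-4)\Omega+O(\tau^2)$. Apply Stokes' theorem on $B_s$ to $\tr(F\wedge F)\wedge\iota_\xi\Omega$. The boundary integrand is
\[
s\Big(|F|^2-|\Lambda F|^2-2|\iota_{\partial_\tau}F|^2+2\langle\Lambda(d\tau\wedge\iota_{\partial_\tau}F),\Lambda F\rangle\Big)\le s(|F|^2+C).
\]
So $e(s)=\int_{B_s}|F|^2$ satisfies $(m-4-Cs^2)e(s)\le se'(s)+Cs^m$. Integrating this inequality proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:scale}]
We recall Uhlenbeck's theorem \cite{Uhlenbeck}, in the form \cite[Theorem 6.1]{Wehrheim}. On a unit ball with nearly Euclidean metric, a connection with $\|F\|_{L^{3m/2}}$ small has a frame in which $d^*A=0$ and $\|A\|_{W^{1,3m/2}}\le C\|F\|_{L^{3m/2}}$. In particular $\sup|A|\le C\|F\|_{L^{3m/2}}$. For a small fixed $\epsilon_0$, define
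\[
\rho(p)=\max\{s\le R_0: s^{3/2}\|F\|_{L^{2m}(B_s(p))}\le\epsilon_0\}.
\]
The condition is scale invariant and passes to sub-balls. So $\rho$ is $1$-Lipschitz and (1) holds. If $n=1$, then $F$ is bounded and $\rho\ge c$.

For (2), choose $q\in B_s(p)$ minimising $\rho(q)/(s-d(p,q))$, and put $s_0=\rho(q)$. Then $s_0\le(s-d(p,q))/10$, and $\rho\ge s_0/2$ on $B_{s_0}(q)$. Rescale $s_0$ to $1$. Now $\|F\|_{L^{2m}(B_1(q))}=\epsilon_0$ and $|\Lambda F|\le Cs_0^2$. Let $e=\|F\|_{L^2(B_2(q))}$.

On each ball $B_{1/2}(q')$ with $q'\in B_1(q)$, interpolation and Uhlenbeck's theorem give a frame with $d^*A=0$ and $|A|\le C\min(1,e^\vartheta)$, for a fixed $\vartheta>0$. The equations
\[
d^*A=0,\qquad (dA)^{0,2}=-(A\wedge A)^{0,2},\qquad\Lambda dA=\Lambda F-\Lambda(A\wedge A)
\]
form an overdetermined elliptic system. Hence $\|F\|_{L^{2m}(B_{1/4}(q'))}\le C(e^\vartheta+s_0^2)$. Covering $B_1(q)$ gives $\epsilon_0\le C(e^\vartheta+s_0^2)$, so $e\ge c$ if $R_1$ is small. Lemma \ref{lem:monotone}, applied at $q$ with the original radii $2s_0$ and $s$, now gives (2) after decreasing $R_1$.

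Let $s\le R\le R_1$. By (2) and Lemma \ref{lem:monotone}, a $4s$-separated subset of $B_R\cap\{\rho\le s/10\}$ has at most $C(R/s)^{m-4}$ points. So $B_R\cap\{\rho\le s/10\}$ has volume at most $Cs^4R^{m-4}$. Summing over dyadic $s$ gives (3).

Part (4) is trivial if $n=1$. Otherwise it follows from the Fefferman-Phong inequality \cite{Fefferman,CF} and a partition of unity. That inequality states that $\int V\psi^2\le C\int|d\psi|^2$ for compactly supported $\psi$ on $\R^m$, provided that $V\geq 0$ and $\int_{B_R}V^q\le CR^{m-2q}$ on all balls, for some $1<q\le m/2$. We apply it with $V=\rho^{-2}$ and $q=7/4$.
\end{proof}

\subsection{A filling lemma}

We use integral currents as in \cite{Federer}. The mass of $T$ is $\mass(T)$ and its mass measure is $\mathfrak m_T$.

\begin{lem}\label{lem:filling}
Let $d\ge1$ and $R_2>0$. There are $c,C>0$ such that every integral $d$-cycle $J$ in $X$ with $\mass(J)\le c$ bounds an integral current $T$ with
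\[
\mass(T)\le C\sum_jR_j^{d+1}.
\]
Here the $R_j\le R_2$ are the radii of disjoint closed balls $B^j$ satisfying $\mathfrak m_J(B^j)\ge cR_j^d$.
\end{lem}

\begin{proof}
By the isoperimetric inequality \cite[4.4.2]{Federer}, every integral $d$-cycle $S$ of small mass bounds an integral current of mass at most $C_0\mass(S)^{1+1/d}$. Let $T$ have least mass among integral currents with boundary $J$. Then $\mass(T)$ is small.

Fix a point $p$ at which $T$ has density at least one, as it does $\mathfrak m_T$-almost everywhere. Put $e(s)=\mathfrak m_T(\bar B_s(p))$. The restriction of $T$ to $\bar B_s(p)$ minimises mass for its boundary. By slicing, that boundary has mass at most $e'(s)+\mathfrak m_J(\bar B_s(p))$ for almost every $s$. Hence
\[
e'(s)+\mathfrak m_J(\bar B_s(p))\ge(e(s)/C_0)^{d/(d+1)} .
\]
For a small constant $\theta$, let $R=\sup\{s:e(s)\ge\theta s^{d+1}\}$. Then $0<R\le R_2/2$ if $\mass(J)$ is small enough. Integrating over $[R,2R]$ gives
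\[
\theta(2R)^{d+1}+R\,\mathfrak m_J(\bar B_{2R}(p))\ge(\theta/C_0)^{d/(d+1)}R^{d+1}.
\]
With $\theta$ fixed small enough, this implies $\mathfrak m_J(\bar B_{2R}(p))\ge cR^d$. We also have $e(10R)\le\theta(10R)^{d+1}$. The lemma follows by applying Vitali's covering lemma to the balls $\bar B_{2R}(p)$.
\end{proof}

\subsection{Quantisation of eigenvalue sums}

We now prove Proposition \ref{prop:quant}. Let $\delta$ be any positive number with $\delta\ge\gamma^{-2}\|D''f(K)\|^2$. We must show that $\dist(\sigma_k,\D)\le C\delta$. Since $\sigma_k$ is bounded, we may assume that $\delta$ is small.

Let $P$ be a measurable field of orthogonal projections onto the span of $k$ eigenvectors of $K$ with eigenvalues $\lambda_1,\dots,\lambda_k$. For a Hermitian matrix $w$, let $\gap(w)$ be its $k$-th largest eigenvalue minus the next one.

\medskip\noindent\emph{Step 1: an approximate projection.}
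Put $s_j=f(\lambda_j)$. Fix a smooth $\chi:\R\to[0,1]$ which is $0$ on $(-\infty,\frac13]$ and $1$ on $[\frac23,\infty)$, and set
\[
u=\chi\big((f(K)-\bar s_{k+1})/\gamma\big),\qquad\psi=3\big(|s_k-\bar s_k|+|s_{k+1}-\bar s_{k+1}|\big)/\gamma .
\]
Then $\|D''u\|^2+\|\psi\|_{H^1}^2\le C\delta$, and $u=P$ outside $Y=\{\psi\ge1\}$. Proposition \ref{prop:scale}(4) gives
\begin{equation}\label{eqn:Y}
\int_Y\rho^{-2}\le C\delta .
\end{equation}

Let $w_0$ be the Hermitian section minimising $\int(|d_Aw_0|^2+\rho^{-2}|w_0-u|^2)$. Comparison with $u$ gives
\begin{equation}\label{eqn:w0}
\int_X\big(|d_Aw_0|^2+\rho^{-2}|w_0-u|^2\big)\le C\delta .
\end{equation}
This section solves $d_A^*d_Aw_0=\rho^{-2}(u-w_0)$. The maximum principle gives $|w_0|\le C$. Elliptic estimates in the frames of Proposition \ref{prop:scale}(1) give $|d_Aw_0|\le C/\rho$. After a $C^1$-small perturbation we may assume that $w_0$ is smooth and still satisfies these bounds.

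\medskip\noindent\emph{Step 2: the bad balls.}
Choose finitely many balls $B_i=B_{\rho_i/10}(p_i)$, with $\rho_i=\rho(p_i)$, such that the balls $\frac12B_i$ cover $X$ and each $2B_i$ meets at most $N$ of the balls $2B_j$. As $\rho$ is $1$-Lipschitz, $N$ depends only on $X$.

Call $B_i$ \emph{bad} if $\gap(w_0)<\frac12$ somewhere in it. In that case $\gap(w_0)<\frac34$ on a ball of radius $c\rho_i$ inside $2B_i$. Every point of this smaller ball either lies in $Y$ or has $|w_0-u|\ge\frac18$. If $W$ is the union of the bad balls, then \eqref{eqn:Y} and \eqref{eqn:w0} give
\begin{equation}\label{eqn:bad}
\int_W\rho^{-2}\le C\sum_{\rm bad}\rho_i^{m-2}\le C\delta .
\end{equation}

\medskip\noindent\emph{Step 3: a random shift.}
Take cut-off functions $0\le\chi_i\le1$ supported in $B_i$, equal to $1$ on $\frac12B_i$, with $|d\chi_i|\le C/\rho_i$. Set
\[
w=w_0+\sum_{\rm bad}\chi_iv_i,\qquad J=\{\gap(w)=0\}.
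\]
Here $v_i$ is a constant Hermitian matrix in the frame at $p_i$. The $v_i$ are independent and uniformly distributed in the ball $|v_i|\le1/(10N)$. We have $|d_Aw|\le C/\rho$, and $\gap(w)\ge\frac14$ outside the union of the bad half-balls $\frac12B_i$.

The set $\mathcal S$ of Hermitian matrices with zero gap is semialgebraic of codimension three. It is smooth where the repeated eigenvalue has multiplicity two, and the rest has codimension at least eight. By Sard's theorem, $w$ is almost surely transverse to the strata of $\mathcal S$. In particular $J$ is empty if $m=2$. For bad $i$ define
\[
\Theta_i=\rho_i^{-m}\int_{\frac12B_i}\gap(w)^{-2}+\rho_i^{3-m}\Hm^{m-3}(J\cap\tfrac12B_i),
\]
omitting the second term if $m=2$.

We claim that the mean of $\Theta_i$ over $v_i$ is at most $C$. For the first term, $\gap^{-2}\le C\dist(\cdot,\mathcal S)^{-2}$ is locally integrable on Hermitian matrices. For the second, rescale $\rho_i$ to $1$. The set of pairs $(p,v_i)$ with $p\in J\cap\frac12B_i$ is then contained in a uniformly Lipschitz image of a bounded part of $\R^m\times\mathcal S$. Slice this set by $v_i$ and use \cite[2.10.25]{Federer}.

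Each $\Theta_i$ depends on at most $N$ of the $v_j$, and each $v_j$ affects at most $N$ of the $\Theta_i$. Fix the $v_j$ one at a time. By Markov's inequality, each choice can be made so that no conditional expectation of a $\Theta_i$ grows by a factor greater than $N+1$, and so that transversality remains almost sure. We obtain a transverse $w$ with
\begin{equation}\label{eqn:theta}
\Theta_i\le C\quad\text{for every bad }i .
\end{equation}

\medskip\noindent\emph{Step 4: comparison with a Chern form.}
On $X\setminus J$ let $\Pi$ be the projection onto the top $k$ eigenvectors of $w$. We have $|d_A\Pi|\le C|d_Aw|/\gap(w)$, and $|\Pi-P|\le C|w_0-u|$ outside $Y\cup W$. Also $|[\phi,\Pi]|\le|D''u|+C|\Pi-P|$ outside $Y$. So \eqref{eqn:Y}--\eqref{eqn:theta} imply
\[
\|d_A\Pi\|^2+\|\Pi-P\|^2+\|[\phi,\Pi]\|^2\le C\delta .
\]
The first Chern form of $\im\Pi$ is
\[
\alpha=\frac i{2\pi}\tr(\Pi F_A+\Pi\,d_A\Pi\wedge d_A\Pi),
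\]
and $\|\alpha\|_{L^1}\le C$. The diagonal blocks of $\Pi-P$ with respect to $P$ agree up to sign with those of $(\Pi-P)^2$. Since $K$ commutes with $P$, this gives $|\tr((\Pi-P)K)|\le C|\Pi-P|^2$. Writing $\phi$ in blocks with respect to $\Pi$ gives $|\tr(\Pi\,i\Lambda[\phi,\phi^*])|\le|[\phi,\Pi]|^2$. Therefore
\begin{equation}\label{eqn:compare}
\Big|\sigma_k-2\pi\int_X\alpha\wedge\frac{\omega^{n-1}}{(n-1)!}\Big|\le C\delta .
\end{equation}
If $n=1$, then $\im\Pi$ is a smooth bundle of bounded degree and the proof is complete. From now on $m\ge4$.

\medskip\noindent\emph{Step 5: filling the singular set.}
Regard $\alpha$ as a current of dimension $m-2$. Near a point of $J$ where the eigenvalue is double, $\Pi$ is the sum of a smooth projection and the positive eigenprojection of a transverse map to traceless Hermitian $2\times2$ matrices. So $\alpha$ has integral $\pm1$ over small linking spheres. This orients that part of $J$, and by Stokes' theorem $\partial\alpha=J$ there. The difference $\partial\alpha-J$ is thus a flat chain supported on a set of dimension at most $m-8$, and it vanishes by \cite[4.1.20]{Federer}. Hence $J=\partial\alpha$ is an integral cycle of dimension $m-3$.

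By \eqref{eqn:bad}, \eqref{eqn:theta}, H\"older's inequality and Proposition \ref{prop:scale}(3),
\[
\int\rho\,d\mathfrak m_J\le C\delta,\qquad\mass(J)\le C\int_W\rho^{-3}\le C\delta^{1/3}.
\]
So Lemma \ref{lem:filling} applies, with $R_2=R_1/2$. Let $B$ be one of its balls, of radius $R$. For small $\eta>0$, \eqref{eqn:theta} and Proposition \ref{prop:scale}(3) give
\[
\mathfrak m_J(B\cap\{\rho\le\eta R\})\le C\int_{2B\cap\{\rho\le3\eta R\}}\rho^{-3}\le C\eta^{1/2}R^{m-3}.
\]
Fix $\eta$ so that this is less than half of the lower bound $cR^{m-3}$ for $\mathfrak m_J(B)$. Then $\int_B\rho\,d\mathfrak m_J\ge cR^{m-2}$. Summing over the disjoint balls, we obtain an integral current $T$ with
\begin{equation}\label{eqn:T}
\partial T=\partial\alpha,\qquad\mass(T)\le C\delta .
\end{equation}

\medskip\noindent\emph{Step 6: integrality.}
The closed current $\alpha-T$ defines a class in $H^2(X;\R)$. We show that its periods are integers. Represent a class in $H_2(X;\Z)$ by a smooth map from a closed oriented surface $S$. Extend this map to a submersion $S\times O\to X$, where $O$ is an open ball of parameters.

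For almost every parameter the surface misses $J$, so the integral of $\alpha$ over it is an integer. For almost every parameter its intersection number with $T$ is also an integer, by slicing. Let $N(\cdot)$ be the difference of these integers. Averaging the surfaces against a smooth probability density $\beta$ with compact support in $O$ gives a smooth closed form dual to $[S]$. So the period equals $\int_O N\beta$ for every such $\beta$. Thus $N$ is constant almost everywhere, and the period is an integer.

The mass of $\alpha-T$ is bounded, so its class lies in a fixed finite subset of the integral lattice. Let $\D$ be the set of pairings of these classes with $2\pi[\omega]^{n-1}/(n-1)!$. Proposition \ref{prop:quant} follows from \eqref{eqn:compare} and \eqref{eqn:T}. \qed

\section{Fast and slow trajectories}\label{sec:rates}

In this section we show that every trajectory has one of the two orders of convergence in Theorem \ref{thm:rate}. For alternatives of this kind near a smooth limit, see \cite{AS}. From now on constants may depend on the trajectory, and $t$ is large.

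Let $K_\infty=K(x_\infty)$. Let $\pi_i(t)$ be the orthogonal projection onto $g_tE_i$, and put
\[
P_i=\pi_i-\pi_{i-1},\qquad\Psi=\sum_i\nu_iP_i,\qquad L=K-\Psi .
\]
Let $\mathfrak p$ be the space of Hermitian endomorphisms $u$ on $X\setminus Z$ with $D''_\infty u=0$. These are parallel, so $\mathfrak p$ is finite-dimensional and its elements have constant norm. Write $L=y+z$, where $y\in\mathfrak p$ and $z$ is $L^2$-orthogonal to $\mathfrak p$.

\begin{prop}[Two orders of convergence]\label{prop:dichotomy}
Exactly one of the following holds.
\begin{itemize}
\item[(F)] All the quantities estimated in Theorem \ref{thm:convergence} decay exponentially.
\item[(S)] $\|x(t)-x_\infty\|\asymp t^{-1/2}$, $\F\asymp t^{-2}$, $\|y\|\asymp t^{-1}$ and $\|z\|=O(t^{-3/2})$.
\end{itemize}
\end{prop}

The proof uses two lemmas. The first shows that the Harder-Narasimhan filtration always splits exponentially fast.

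\begin{lem}\label{lem:HN}
For each $i$, $\|D''\pi_i\|+\|\dot\pi_i\|=O(e^{-ct})$. The projection $\pi_i(t)$ converges almost everywhere to the spectral projection $\pi_i^\infty$ of $K_\infty$ for $\nu_1,\dots,\nu_i$. Moreover,
\[
\|\Psi-K_\infty\|=O(e^{-ct}),\qquad\|L\|^2=\F+O(e^{-ct}).
\]
\end{lem}

\begin{proof}
Let $i<l$ and $k=\rank E_i$. Choose $\nu_{i+1}<a<b<\nu_i$, and put $s_0=(a+b)/2$. Let $f$ be $0$ below $a$, $1$ above $b$, and linear in between. Let $\Phi$ be the primitive of $f$ which vanishes below $a$. On bounded intervals,
\[
0\le\Phi(s)\le Cf(s)^2,\qquad0\le\Phi(s)-(s-s_0)\le C(1-f(s))^2 .
\]
Set $I=\int_X\tr\Phi(K)+ks_0-\deg E_i$. Each $\lambda_j$ tends to $\mu_j$ in $L^2$. So each of the functions $1-f(\lambda_j)$ for $j\le k$, and $f(\lambda_j)$ for $j>k$, vanishes on at least half of $X$. The Poincar\'e inequality gives
\[
0\le I-(\sigma_k-\deg E_i)\le C\|D''f(K)\|^2 .
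\]
Add $\deg E_i$ to $\D$. Since $\sigma_k\to\deg E_i$ and $\D$ is finite, Proposition \ref{prop:quant} gives $|\sigma_k-\deg E_i|\le C\|D''f(K)\|^2$. Thus $I\le C\|D''f(K)\|^2$.

The divided differences of $f$ lie in $[0,(b-a)^{-1}]$. Using \eqref{eqn:heat} and smooth approximations of $f$, we get
\[
\dot I=-2\langle D''K,D''f(K)\rangle\le-2(b-a)\|D''f(K)\|^2\le-cI .
\]
Hence $\sigma_k-\deg E_i\le I\le Ce^{-ct}$. By \eqref{eqn:chernweil},
\begin{equation}\label{eqn:defect}
\sigma_k-\deg E_i=\|D''\pi_i\|^2+\int_X\big(\lambda_1+\cdots+\lambda_k-\tr(\pi_iK)\big).
\end{equation}
On the Grassmannian of a fibre, the function $\pi\mapsto\tr(\pi K)$ has maximum $\lambda_1+\cdots+\lambda_k$ and bounded Hessian. The equation $\dot g_t=-Kg_t$ says that $\dot\pi_i$ is minus the gradient of this function:
\begin{equation}\label{eqn:riccati}
\dot\pi_i=-(\pi_i^\perp K\pi_i+\pi_iK\pi_i^\perp).
\end{equation}
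So the integrand in \eqref{eqn:defect} is at least $c|\dot\pi_i|^2$, which proves the first claim.

It follows that $\pi_i$ converges almost everywhere, and exponentially in $L^2$. By \eqref{eqn:defect} the limit maximises $\tr(\pi K_\infty)$, so it is $\pi_i^\infty$. Finally, \eqref{eqn:chernweil} gives $\langle K,\Psi\rangle=|\mu|^2+O(e^{-ct})$, and $\|\Psi\|^2=|\mu|^2$. This gives the formula for $\|L\|^2$.
\end{proof}

\begin{lem}\label{lem:yz}
We have
\begin{gather}
\|y\|\le C\|x(t)-x_\infty\|^2+Ce^{-ct},\label{eqn:y}\\
\frac d{dt}\|z\|^2\le-2G^2-c\|z\|^2+C\ell^6+Ce^{-ct}.\label{eqn:z}
\end{gather}
\end{lem}

\begin{proof}
Put $b=x(t)-x_\infty$ and let $u\in\mathfrak p$. Since $Z$ has zero capacity, there are cut-off functions $0\le\chi_j\le1$ which vanish near $Z$ and tend to $1$ in $H^1$. Apply \eqref{eqn:moment} at $x_\infty$ to $\chi_ju$, and let $j\to\infty$. The linear term tends to zero, which leaves $|\langle K-K_\infty,u\rangle|\le C\|b\|^2\|u\|$. Together with Lemma \ref{lem:HN}, this proves \eqref{eqn:y}.

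On $X\setminus Z$ we have $D''u=[b,u]$. So $u\in H^1(X)$ and $\|D''u\|\le C\ell\|u\|$. Since $K=\Psi+y+z$, it follows that
\[
\|D''K-D''z\|\le C\ell^3+Ce^{-ct}.
\]

We also have $\|D''u\|\ge c\|u\|$ for all Hermitian $u\perp\mathfrak p$ in $H^1$ and all large $t$. If not, there are times $t_j\to\infty$ and $u_j\perp\mathfrak p$ with $\|u_j\|=1$ and $\|D''_{t_j}u_j\|\to0$. By Kato's and Sobolev's inequalities, $|u_j|$ is bounded in $L^q$ for some $q>2$. By Rellich's theorem on compact subsets of $X\setminus Z$, a subsequence then converges in $L^2(X)$. Its limit has norm one, lies in $\mathfrak p$, and is orthogonal to $\mathfrak p$, which is impossible.

Now \eqref{eqn:heat} gives
\begin{align*}
\frac d{dt}\|z\|^2&=-4\langle D''K,D''z\rangle-2\langle\dot\Psi,z\rangle\\
&=-2G^2-2\|D''z\|^2+2\|D''K-D''z\|^2+O(e^{-ct}),
\end{align*}
and \eqref{eqn:z} follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dichotomy}]
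For small $\kappa>0$, define $v>0$ by $v^2=\|z\|^2+\ell^6+e^{-\kappa t}$. Then $v\to0$. Since $\ell$ is nonincreasing, \eqref{eqn:z} gives $2v\dot v\le-2G^2-\frac\kappa2v^2+C\ell^6$. Divide by $2v$, and use $\ell^3\le v$ and the arithmetic-geometric mean inequality. For some $c_1>0$ we obtain
\begin{equation}\label{eqn:v}
\dot v\le-c_1(G+v)+C\ell^3 .
\end{equation}
Put $\zeta=c_1\ell-v$. As $\dot\ell=-G$, there is $t_0$ such that for $t\ge t_0$,
\[
\dot\zeta\ge c_1v-C\ell^3\ge c_1v-C(|\zeta|^3+v^3)\ge-C|\zeta|^3 .
\]

Suppose that $\zeta\le0$ for all $t\ge t_0$. Then $c_1\ell\le v$, and \eqref{eqn:v} shows that $v$ decays exponentially. So do $\ell$ and $z$, then $y$ by \eqref{eqn:y}, and then $\F$ by Lemma \ref{lem:HN}. The $C^j$ estimates follow from \eqref{eqn:interior}. This is case (F).

Otherwise $\zeta$ is positive at some time after $t_0$, and the differential inequality gives $\zeta\ge ct^{-1/2}$ from then on. With \eqref{eqn:length}, this yields $\ell\asymp t^{-1/2}$ and $\F\asymp t^{-2}$. Now \eqref{eqn:v} gives $\|z\|\le v=O(t^{-3/2})$, and Lemma \ref{lem:HN} gives $\|y\|\asymp t^{-1}$. Finally \eqref{eqn:y} gives $\|x(t)-x_\infty\|\ge ct^{-1/2}$. This is case (S).
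\end{proof}

\section{Algebraic description of the two cases}\label{sec:algebraic}

The following proposition completes the proof of Theorem \ref{thm:rate}.

\begin{prop}\label{prop:algebraic}
Case {\rm(F)} holds if and only if every $Q_i^{**}$ is polystable.
\end{prop}

By uniqueness of Seshadri factors, $Q_i^{**}$ is polystable exactly when $Q_i^{**}\cong W_i$. Let $U$ be the open set obtained from $X$ by removing $Z$, $\Sigma$ and the points where some $E_i$ is not a sub-bundle. Then $\Hm^{m-3}(X\setminus U)=0$, and $U=X$ if $n=1$. Holomorphic functions extend across $X\setminus U$ by Shiffman's theorem \cite{Shiffman}. Hence so do morphisms between reflexive Higgs sheaves.

Over $U$, let $Q_i(t)$ be $\im P_i(t)$ with its induced metric and subquotient Higgs structure. Let $Q_i^\infty\cong W_i|_U$ be the $\nu_i$-eigenbundle of $K_\infty$.

\begin{lem}\label{lem:uniform}
On each compact subset of $U$, and for large $t$,
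\[
|\pi_i(t)-\pi_i^\infty|\le C\sup_{s\ge t}|K(s)-K_\infty| .
\]
Moreover $Q_i(t)\to Q_i^\infty$ smoothly on compact subsets.
\end{lem}

\begin{proof}
Work at a point where $\pi_i(t)\to\pi_i^\infty$, and put $d=|\pi_i-\pi_i^\infty|$. The projection $\pi_i^\infty$ is a nondegenerate maximum of $\tr(\pi K_\infty)$. So \eqref{eqn:riccati} gives $\dot d\ge cd-C|K-K_\infty|$ whenever $0<d\le d_0$, for a fixed $d_0>0$. Let $t$ be large enough that the right side of the asserted bound is less than $d_0$ on the compact set. If the bound failed at time $t$, with its constant chosen large, then $d$ would stay bounded away from zero at all later times. So the bound holds almost everywhere, and everywhere by continuity.

The sub-bundles $g_tE_i$ are holomorphic for smoothly convergent holomorphic structures. Write them as graphs over $\im\pi_i^\infty$. Elliptic regularity then improves uniform convergence to smooth convergence.
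\end{proof}

The next lemma takes limits of normalised holomorphic maps, as in \cite{Donaldson}. A Hartogs argument prevents these maps from concentrating near $X\setminus U$. An argument of this type is used on surfaces in \cite{DW}.

\begin{lem}\label{lem:maps}
Suppose that $Q_i^{**}\cong W_i$, and let $t_j\to\infty$. After passing to a subsequence, there are Higgs morphisms $f_j:Q_i^\infty\to Q_i(t_j)$ which converge to the identity on compact subsets of $U$.
\end{lem}

\begin{proof}
Let $H_j$ be the space of such morphisms over $U$. By the hypothesis and the extension property, it has the same finite dimension as the space $H_\infty$ of Higgs endomorphisms of $Q_i^\infty$.

We claim that there is a compact $U_0\subset U$ such that, for each compact $U_1\subset U$,
\[
\sup_{U_1}|f|\le C(U_1)\|f\|_{L^2(U_0)}\qquad\text{for $f\in H_j$ and $j$ large}.
\]
In a chart, almost every complex line through a given point avoids $X\setminus U$ except possibly at that point, because $\Hm^{m-2}(X\setminus U)=0$. So each $o\in X\setminus U$ is the centre of a small disc with boundary in $U$. Let $N_o\subset U$ be a compact neighbourhood of this boundary. Every $p\in U$ close enough to $o$ is the centre of a closed disc which lies entirely in $U$ and has boundary in the interior of $N_o$.

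Near that disc the curvatures are bounded uniformly in $j$. Hence $\log|f|$ becomes subharmonic on the disc, and on its small translates, after adding a fixed quadratic function. The maximum principle gives $|f|\le C\sup_{N_o}|f|$ near $p$. Cover $X\setminus U$ by finitely many such neighbourhoods of points $o$. Let the interior of $U_0$ contain the complement of their union and the corresponding sets $N_o$. The claim then follows from interior estimates.

By the claim, $L^2(U_0)$-orthonormal bases of $H_j$ converge along a subsequence to an orthonormal family in $H_\infty$. This family is a basis, since the dimensions agree. So every element of $H_\infty$, including the identity, is a limit of elements of $H_j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:algebraic}]
Suppose that (F) holds. By Lemma \ref{lem:uniform}, $L$ decays exponentially on compact subsets of $U$. The map $f_t=e^{\nu_it}P_i(t)g_t$ is a Higgs isomorphism from $Q_i|_U$ to $Q_i(t)$. For a nonzero vector $\xi$ in a fibre of $Q_i$,
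\[
\frac d{dt}\log|f_t\xi|=-\frac{\langle Lf_t\xi,f_t\xi\rangle}{|f_t\xi|^2}.
\]
Thus $f_t$ and $f_t^{-1}$ are locally uniformly bounded. A subsequence converges to an isomorphism $Q_i|_U\to Q_i^\infty$, which extends to an isomorphism $Q_i^{**}\cong W_i$.

Conversely, suppose that $Q_i^{**}\cong W_i$ for all $i$ and that (S) holds. Along some $t_j\to\infty$, the sections $L/\|L\|$ converge in $L^2$ to a nonzero $\hat y\in\mathfrak p$. Being parallel and commuting with $\phi_\infty$ and $\phi_\infty^*$, the endomorphism $\hat y$ commutes with $K_\infty$. By \eqref{eqn:chernweil} and Lemma \ref{lem:HN}, $\langle L,P_i\rangle=O(e^{-ct})$. Since $\|L\|\asymp t^{-1}$, the trace of $\hat y$ on each $Q_i^\infty$ vanishes. So $\hat y$ has a negative eigenvalue on some $Q_i^\infty$. Let $P'$ be the projection onto the corresponding eigenbundle in $Q_i^\infty$. It extends to a direct summand $W'$ of $W_i$, which has slope $\nu_i$.

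Take $f_j$ as in Lemma \ref{lem:maps}, and regard it as a morphism $W_i\to Q_i^{**}$. It is injective for large $j$. Define $E_{i-1}\subset S_j\subset E_i$ by letting $S_j/E_{i-1}$ be the intersection of $Q_i$ with the saturation of $f_j(W')$. Then $S_j$ is saturated and $\phi$-invariant, and $S_j/E_{i-1}$ has slope at least $\nu_i$.

At time $t_j$, let $P_j'$ be the orthogonal projection onto $g_{t_j}S_j$, minus $\pi_{i-1}$. Then $P_j'\to P'$ on compact subsets of $U$, and hence in $L^2$. Applying \eqref{eqn:chernweil} to $S_j$ and to $E_{i-1}$ gives
\[
\langle L,P_j'\rangle\ge-\|D''\pi_{i-1}\|^2\ge-Ce^{-ct_j}.
\]
Divide by $\|L\|$ and let $j\to\infty$. This gives $\langle\hat y,P'\rangle\ge0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:semistable}]
Here $Q_1^{**}=E$ is not polystable, so $\|K-\nu\id\|^2=\F\asymp t^{-2}$. This gives the lower bound. The mean value inequality for subsolutions of the heat equation gives
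\begin{equation}\label{eqn:meanvalue}
\sup_X|K(t)-\nu\id|\le C_X\F(t-1)^{1/2},
\end{equation}
where $C_X$ depends only on $X$. This gives the upper bound.
\end{proof}

\section{Dependence on the singularities}\label{sec:example}

We finish by using the bound $\|K\|=O(t^{-1})$ to show that the metric must degenerate faster when the singularity is worse.

\begin{proof}[Proof of Theorem \ref{thm:example}]
Let $o\in\mathbb P^2$ have affine coordinates $(z_1,z_2)$ centred at it, and let $\mathcal I$ be the ideal sheaf $(z_1^a,z_2^a)$ of a subscheme supported at $o$. Since $H^2(\mathbb P^2,\mathcal O)=0$, the Serre construction \cite[Chapter I, Section 5]{OSS} gives a vector bundle $E_a$ and an exact sequence
\[
0\longrightarrow\mathcal O\xrightarrow{\ s\ }E_a\longrightarrow\mathcal I\longrightarrow0 ,
\]
where $s$ vanishes to order $a$ at $o$. The bundle is semistable of degree zero. A saturated subsheaf of rank one and degree zero is a trivial line bundle. As $h^0(E_a)=1$, the image of $s$ is the only one.

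Let $b(t)=\sup_X\log\tr h_t$. The function $\tr K$ solves the heat equation and has mean zero, so it decays exponentially and $\log\det h_t$ stays bounded. Hence $e^{-b-C}\le h_t\le e^b$.

Put $\varphi=\log|g_ts|^2$, and let $\pi$ be the projection onto the line spanned by $g_ts$. The curvature formula for this line gives
\[
\tfrac12\Delta\varphi=|D''\pi|^2-\tr(\pi K).
\]
This holds on all of $X$ in the sense of distributions, because the singularity is logarithmic and the real dimension is four. By \eqref{eqn:chernweil} and Theorem \ref{thm:convergence},
\[
\|\Delta\varphi\|_{L^1}\le C\|K\|\le C/t .
\]
The Green's function is $O(\dist^{-2})$. So the mean of $\varphi$ over $B_R(o)$ differs from its mean over $X$ by at most $C/(R^2t)$.

Take $R=t^{-1/2}$. The mean over $B_R(o)$ is at most $b+2a\log R+C$, and the mean over $X$ is at least $-b-C$. Therefore
\[
b(t)\ge\frac a2\log t-C .
\]
By \cite[Lemma 3.1]{Simpson}, $\Delta\log\tr h_t\ge-C$. Green's formula then shows that $b-\log\tr h_t$ is bounded in $L^1$, which proves the first assertion.

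Finally, $b$ is locally Lipschitz and $\dot b\le2\sup_X|K|$ almost everywhere. With \eqref{eqn:meanvalue}, the lower bound for $b$ gives $\limsup t\F(t)^{1/2}\ge a/(4C_X)$, which proves the second assertion.
\end{proof}

\end{document}
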